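# Ginzburg–Landau theory with de Gennes' boundary condition from BCS theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Ginzburg–Landau (GL) functional from the nonlinear BCS functional on an arbitrary smooth bounded domain in $\mathbb R^3$, with Dirichlet walls and an external magnetic field, at weak coupling. The order parameter obeys de Gennes' magnetic Neumann condition. Let $\xi$ be the coherence length in units of the inverse Fermi momentum. The result holds for sample sizes $\xi\ll L\ll\xi^2$, up to powers of $\log\xi$. The exponent $2$ is optimal, because boundary superconductivity takes over in larger samples. We also prove an inequality conjectured by Roos and Seiringer, in the spherically averaged form that gives boundary superconductivity in three dimensions at every positive chemical potential.

## 1. Introduction

In a finite sample, GL theory is used with the boundary condition $n\cdot(-i\nabla+2A)\psi=0$. De Gennes [1] argued that this follows from BCS theory, although the electrons obey a Dirichlet condition. Samoilenka and Babaev [2] found that a boundary can raise the critical temperature, which calls the argument into question.

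The best previous rigorous results are as follows.

- Without a boundary, GL theory was derived by Frank, Hainzl, Seiringer and Solovej [3]. Deuchert, Hainzl and Maier [4] included magnetic flux, and Frank, Hainzl and Ou Yang [5] treated critical points. These works concern periodic systems at fixed coupling.
- With a boundary, Frank, Lemm and Simon [6] derived Gross–Pitaevskii theory, with Dirichlet conditions, at zero temperature and low density.
- For the linearized BCS equation, Hainzl, Roos and Seiringer [7] proved that the half-line has a higher critical temperature than the line at weak coupling. Roos and Seiringer [8] extended this to half-spaces. In three dimensions they needed a sign condition, which they verified for small chemical potential.
- For the nonlinear functional on half-spaces, Roos [9] excluded superconductivity above $(1+o(1))T_c$ at weak coupling.

The derivation of GL theory in a domain with boundary was raised in [7] and was recently described as open by Lemm and Roos [10]. We carry it out here.

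### The model

We use units in which the kinetic energy is $-\nabla^2$ and the chemical potential is $1$. Any positive chemical potential reduces to this by scaling.

Let $V\ge0$ be bounded, radial and supported in $|x|\le R_0$. Put $v=\sqrt V$ and $j(x)=\sin|x|/|x|$. We assume s-wave pairing: with $j_\ell$ the spherical Bessel functions,
$$e_0:=\int Vj^2\,dx>\int V(x)j_\ell(|x|)^2dx\qquad(\ell\ge1).$$
For $V\ne0$ this holds if $\hat V\ge0$ or if $R_0$ is small.

Let $h_0=-\nabla^2-1$ on $\mathbb R^3$ and $F_T(e)=\tanh(e/2T)/e$. Let $b(T)$ be the largest eigenvalue of $B_T=vF_T(h_0)v$; it decreases strictly in $T$. At coupling $\lambda>0$, the bulk critical temperature is defined by $b(T_c)=1/\lambda$. The coherence length $\xi=1/T_c$ satisfies $\log\xi\asymp1/\lambda$ as $\lambda\to0$.

Fix a bounded smooth domain $\Omega\subset\mathbb R^3$ and $A\in C_c^\infty(\mathbb R^3;\mathbb R^3)$. The sample is $U=L\Omega$. Set
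$$A_L=L^{-1}A(\cdot/L),\qquad h=(-i\nabla+A_L)^2-1,\qquad \varepsilon=\xi/L,$$
where $h$ has Dirichlet conditions on $\partial U$. A state is an operator
$$\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},\qquad 0\le\Gamma\le1,\qquad \operatorname{Tr}(h+2)\gamma<\infty,$$
on $L^2(U)\oplus L^2(U)$. The BCS functional is
$$\mathcal F(\Gamma)=\operatorname{Tr}h\gamma+T\operatorname{Tr}\Gamma\log\Gamma-\lambda\iint V(x-y)|\alpha(x,y)|^2dx\,dy .$$
The normal state $\Gamma_0$ has $\alpha=0$ and $\gamma=(1+e^{h/T})^{-1}$.

With $\Pi=-i\nabla+2A$, the GL functional is
$$\mathcal E_D(\psi)=\int_\Omega\big(\kappa_1|\Pi\psi|^2-D|\psi|^2+\kappa_2|\psi|^4\big),\qquad \kappa_1=\frac{7\zeta(3)}{12\pi^2},\quad\kappa_2=\frac{7\zeta(3)}{16\pi^2}.$$
It is defined on all of $H^1(\Omega)$, so its minimizers satisfy $n\cdot\Pi\psi=0$ on $\partial\Omega$. Let $D_c$ be the lowest Neumann eigenvalue of $\kappa_1\Pi^2$.

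### Results

**Theorem 1.** There is an absolute constant $K$ with the following property. Let $\lambda\to0$, and let $L=L(\lambda)$ satisfy
$$\lambda^{-K}\xi\le L\le\lambda^K\xi^2. \tag{1.1}$$

(i) For $T=T_c(1-D\varepsilon^2)$, locally uniformly in $D\in\mathbb R$,
$$\inf\mathcal F-\mathcal F(\Gamma_0)=\frac{\xi^2}{8\pi^2L}\Big(\min_{H^1(\Omega)}\mathcal E_D+o(1)\Big).$$

(ii) Fix $D$ and take $T$ as in (i). Suppose $\mathcal F(\Gamma)\le\mathcal F(\Gamma_0)$ and $\mathcal F(\Gamma)\le\inf\mathcal F+o(\xi^2/L)$. Then, along a subsequence, there is a minimizer $\psi$ of $\mathcal E_D$ such that in $L^2(U\times U)$
$$-2\lambda V(x-y)\alpha(x,y)=\frac{\varepsilon T_c}{e_0}(Vj)(x-y)\,\psi(y/L)+o(\varepsilon T_cL^{3/2}).$$

(iii) Fix $D_1<D_c<D_2<D_3$ and let $\lambda$ be small. Then $\Gamma_0$ is the unique minimizer for all $T\ge T_c(1-D_1\varepsilon^2)$. It is not a minimizer for $T=T_c(1-D\varepsilon^2)$ with $D\in[D_2,D_3]$.

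Part (iii) derives the eigenvalue problem on which the theory of surface superconductivity and of the field $H_{c3}$ is based; see [11].

**Theorem 2.** Let $A=0$, and suppose that $\partial\Omega$ contains an open piece of a plane. Let $\lambda\to0$ and $L/(\lambda\xi^2)\to\infty$. Then for every fixed $D\in\mathbb R$ and small $\lambda$, the normal state is not a minimizer at $T=T_c(1-D\varepsilon^2)$.

Here $D_c=0$, so the conclusion of Theorem 1(iii) fails. For $L=\xi^s$, de Gennes' condition is thus correct when $1<s<2$ and false in general when $s\ge2$. Section 7 also proves the sign condition of [8] for all our potentials.

We do not treat the crossover $L\asymp\lambda\xi^2$, where we expect a Robin condition of the type proposed in [2]. We make no attempt to optimize $K$.

### Method

We start from the Matsubara determinant formula, which is standard in physics (see [2]). We rewrite it as a quadratic form plus nonnegative terms, and obtain the GL gradient and quartic terms from the latter by convex duality. Near the wall the quadratic form need not be almost nonnegative. We overcome this by a similarity transformation inside the determinant. The main analytic input is a pointwise bound on Friedel oscillations near a curved wall, proved with Mourre's differential inequality [12]; compare Ivrii's pointwise Weyl laws [13].

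We also use the column decomposition of [3], the magnetic phase approximation of [14], and a compactness argument in the spirit of [15].

**Notation.** We write $\|\cdot\|$ for the $L^2$ or operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. Functions on $U$ are extended by zero. We put $r(x)=\operatorname{dist}(x,\partial U)$, and $1_\rho$ is the indicator of $\{r<\rho\}$. Sums over $\omega$ run over $\omega_n=(2n+1)\pi T$, $n\ge0$. Implicit constants are independent of $\lambda,L,T,\omega$. We set
$$G=(h-i\omega)^{-1},\qquad G_0=(h_0-i\omega)^{-1},\qquad G_0(x)=\frac{e^{ik|x|}}{4\pi|x|},\qquad k=\sqrt{1+i\omega}.$$
The transpose $G^{\mathsf T}$ is $G$ with $A$ replaced by $-A$, so it obeys the same estimates. Note that
$$F_T(h)=4T\sum_\omega G^*G=4T\sum_\omega\omega^{-1}\operatorname{Im}G .$$

## 2. Bulk facts and an exact formula

We recall the weak-coupling argument of [16]. For $\omega\le1$ we have $\operatorname{Im}G_0(x)=j(x)/4\pi+O(\omega)$ locally uniformly. Hence
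$$B_T=\frac{\log(1/T)}{2\pi^2}\,v(j*)v+O(1)\qquad(T\to0).$$
The nonzero eigenvalues of $v(j*)v$ are the numbers $\int Vj_\ell^2$. So for $T\asymp T_c$ and small $\lambda$, the eigenvalue $b(T)$ is simple, with a gap $\gtrsim1/\lambda$. Its normalized eigenfunction $\varphi_*$ can be taken real and radial, and it tends to $vj/\sqrt{e_0}$.

Put $t=v\varphi_*$ and $\tau=\int tj$, so that $\tau\to\sqrt{e_0}$. First-order perturbation theory and $\int T\partial_TF_T(e)\,de=-2$ give
$$Tb'(T)=-\tau^2/(2\pi^2)+o(1). \tag{2.1}$$
For $\omega\le1$, the mean value property of the Helmholtz equation gives
$$G_0*t=\tau_\omega G_0+q,\qquad \operatorname{supp}q\subset\{|x|\le R_0\},\quad\|q\|\lesssim1,\quad\tau_\omega=\tau+O(\omega). \tag{2.2}$$
Also $\||x|^mG_0\|\lesssim\omega^{-m-1/2}$ for $\omega\le1$. As $\omega\to0$,
$$\int|G_0(z)|^2z_iz_l\,dz=\frac{\delta_{il}+o(1)}{6\pi\omega^3},\qquad\int|(G_0^*G_0)(z)|^2dz=\frac{1+o(1)}{8\pi\omega^3}. \tag{2.3}$$

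Let $\varphi\in L^2(U\times U)$ be symmetric and supported in $|x-y|\le R_0$. Put $\varphi_y=\varphi(\cdot,y)$ and $v_y=v(\cdot-y)$. Let $\Delta$ be the operator with kernel $v(x-y)\varphi(x,y)$, and let $\Psi=\Psi_\omega=G\Delta$. Define
$$\mathcal N(\Psi)=2\|\Psi\|_2^2-2\log|\det(1+\Psi\bar\Psi)|$$
and
$$\begin{aligned}\mathcal G(\varphi)&=\lambda^{-1}\|\varphi\|^2-4T\sum_\omega\log|\det(1+\Psi\bar\Psi)|\\&=\int_U\langle\varphi_y,(\lambda^{-1}-v_yF_T(h)v_y)\varphi_y\rangle\,dy+2T\sum_\omega\mathcal N(\Psi_\omega).\end{aligned} \tag{2.4}$$

**Lemma 3.** We have $4(\mathcal F(\Gamma)-\mathcal F(\Gamma_0))\ge\mathcal G(-2\lambda v\alpha)$ and $4(\inf\mathcal F-\mathcal F(\Gamma_0))=\inf\mathcal G$.

*Proof.* We have $-\lambda\|v\alpha\|^2=\min_\varphi\{\|\varphi\|^2/4\lambda+\operatorname{Re}\langle\Delta,\alpha\rangle\}$, attained at $\varphi=-2\lambda v\alpha$. So it suffices to show, for symmetric Hilbert–Schmidt $\Delta$, that
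$$\inf_\Gamma\{\operatorname{Tr}h\gamma+T\operatorname{Tr}\Gamma\log\Gamma+\operatorname{Re}\langle\Delta,\alpha\rangle\}-\mathcal F(\Gamma_0)=-T\sum_\omega\log|\det(1+\Psi\bar\Psi)|.$$

First let $\Delta=P\Delta\bar P$, with $P$ a finite-rank spectral projection of $h$. Then $H_\Delta=\begin{pmatrix}h&\Delta\\ \bar\Delta&-\bar h\end{pmatrix}$ differs from $H_0$ only on a finite-dimensional invariant subspace. By the Gibbs variational principle, the left side equals
$$-\tfrac T2\operatorname{Tr}\big[\log\cosh(H_\Delta/2T)-\log\cosh(H_0/2T)\big].$$
The identity now follows from $\cosh(x/2T)=\prod_\omega(1+x^2/\omega^2)$ and
$$(H_0-i\omega)^{-1}(H_\Delta-i\omega)=1+\mathsf K,\qquad \mathsf K=\begin{pmatrix}0&\Psi\\-\bar\Psi&0\end{pmatrix},$$
since $\det(1+\mathsf K)=\det(1+\Psi\bar\Psi)$.

Both sides are continuous in $\Delta$. On the left, use $\|\alpha\|_2^2\le\operatorname{Tr}\gamma$ and the fact that $\operatorname{Tr}(h-1)\gamma+T\operatorname{Tr}\Gamma\log\Gamma$ is bounded below. On the right, $1+\mathsf K$ is always invertible, and the terms are $O(\|\Delta\|_2^2\omega^{-2})$ for large $\omega$. ∎

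**Lemma 4.**

(a) $\mathcal N(\Psi)\ge\frac18\|\Psi-\Psi^{\mathsf T}\|_2^2$.

(b) If $\|\Psi\|$ is small, then $\mathcal N(\Psi)\le(1+C\|\Psi\|)\big(\|\Psi-\Psi^{\mathsf T}\|_2^2+\|\Psi\Psi^*\|_2^2\big)$.

(c) Let $\Theta_1=\Theta_1^*$ and $\Theta_2$ have operator norm at most $\delta\le\frac14$. Then
$$\mathcal N(\Psi)\ge2\operatorname{Tr}\Theta_1\Psi\Psi^*+2\operatorname{Re}\langle\Theta_2,\Psi-\Psi^{\mathsf T}\rangle-(1+C\delta)(\|\Theta_1\|_2^2+\|\Theta_2\|_2^2).$$

(d) If $s$ is a positive function with $s$ and $1/s$ bounded, then $\log|\det(1+\Psi\bar\Psi)|\le\|s\Psi s^{-1}\|_2^2$.

*Proof.* By approximation we may work in finite dimensions.

(a) Put $\mathsf K$ in Schur triangular form, with eigenvalues $z_i$ and strictly triangular part $N$. Since $\mathsf K$ is similar to $-\mathsf K$,
$$\mathcal N=\|N\|_2^2+\sum_i\big(|z_i|^2-\log|1-z_i^2|\big).$$
Since $|1-z^2|^2=(1+|z|^2)^2-4(\operatorname{Re}z)^2$, each summand is at least
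$$|z|^2-\log(1+|z|^2)+\frac{2(\operatorname{Re}z)^2}{(1+|z|^2)^2}\ge\tfrac14(\operatorname{Re}z)^2 .$$
For the last inequality, treat $|z|\le1$ and $|z|\ge1$ separately. Finally,
$$2\|\Psi-\Psi^{\mathsf T}\|_2^2=\|\mathsf K+\mathsf K^*\|_2^2=2\|N\|_2^2+4\sum_i(\operatorname{Re}z_i)^2.$$

(b), (c) We have $\mathcal N=\operatorname{Tr}[X-\log(1+X)]$, where
$$X=(1+\mathsf K)(1+\mathsf K)^*-1=\begin{pmatrix}\Psi\Psi^*&\Psi-\Psi^{\mathsf T}\\(\Psi-\Psi^{\mathsf T})^*&\overline{\Psi\Psi^*}\end{pmatrix}.$$
Taylor's theorem gives (b). For (c), use
$$x-\log(1+x)\ge xy+y+\log(1-y)\qquad(x>-1,\ y<1).$$
Apply this to the eigenvalues of $X$ and of $\begin{pmatrix}\Theta_1&\Theta_2\\ \Theta_2^*&\bar\Theta_1\end{pmatrix}$, and sum with the squared overlaps of their eigenvectors as weights.

(d) With $\Psi_s=s\Psi s^{-1}$, the operator $\Psi\bar\Psi$ is similar to $\Psi_s\bar\Psi_s$, whose trace norm is at most $\|\Psi_s\|_2^2$. ∎

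## 3. The Green function near the wall

In Sections 3–6 we assume (1.1) with $K\ge4$, that $\lambda$ is small, and that $T\ge T_c/2$. Thus $\omega\ge T_c\gg1/L$ and $\log L\asymp1/\lambda$. Elliptic estimates in $U$ hold uniformly in $L$.

We use the Combes–Thomas bound
$$\|1_SG1_{S'}\|\lesssim\omega^{-1}e^{-c\min(\omega,1)\operatorname{dist}(S,S')}. \tag{3.1}$$
If $\min(\omega,1)\operatorname{dist}(S,S')\gtrsim\lambda^{-2}$, the exponential is $O(L^{-N})$ for every $N$. We call such terms *negligible*.

Define
$$\Phi(x,y)=-\int_0^1A_L(y+s(x-y))\cdot(x-y)\,ds,\qquad g_y(x)=e^{i\Phi(x,y)}G_0(x-y).$$
The field $A_L+\nabla_x\Phi$ is orthogonal to $x-y$, is $O(1/L)$, and has divergence $O(L^{-2})$. Therefore
$$(h-i\omega)g_y=\delta_y+O(L^{-2}|g_y|). \tag{3.2}$$
Let $\theta$ be a cutoff at scale $r(y)$ around $y$, supported in $U$. Applying $G$ to $(h-i\omega)\theta g_y$ gives
$$\|G(\cdot,y)-g_y\|\lesssim L^{-2}\omega^{-3/2}\qquad\text{if }\omega\le1,\ \omega r(y)\gtrsim\lambda^{-2}. \tag{3.3}$$

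Throughout, $\mathsf B=U\cap\{|x-y|<R\}$ with any fixed $R$. Replacing $\theta g_y$ by $\theta G_01_{\mathsf B}$, and using $|\nabla\theta|+|A_L|\lesssim1/r(y)$, gives
$$\|(G-G_0)1_{\mathsf B}\|\lesssim\omega^{-1}(1+r(y))^{-1}\qquad\text{if }\omega\ge1. \tag{3.4}$$

**Lemma 5 (Rellich estimate).** For $w\in H^2\cap H_0^1(U)$ and $1\le\rho\le cL$,
$$\rho^{-3}\|w\|^2_{H^1(r<\rho)}\lesssim\int_U|(\nabla^2+1)w|\,(|w|+|\nabla w|)+L^{-1}\|w\|_{H^1}^2 .$$

*Proof.* Let $\theta=\theta_0(r/L)$ cut off to a collar in which $r$ is smooth. Put
$$P_1=\int\frac{\theta\rho|\partial_rw|^2}{(\rho+r)^2},\qquad P_2=\operatorname{Re}\int\frac{\theta\rho\,\bar w\,\partial_rw}{(\rho+r)^3},\qquad P_3=\int\frac{\theta\rho|w|^2}{(\rho+r)^4}.$$
Let $Y=\theta\frac r{\rho+r}\nabla r$, which vanishes on $\partial U$. Up to errors $O(L^{-1}\|w\|_{H^1}^2)$, integration by parts gives
$$\operatorname{Re}\big\langle(Y\cdot\nabla+\tfrac12\operatorname{div}Y)w,(-\nabla^2-1)w\big\rangle=P_1-P_2,\qquad 3P_3=2P_2.$$
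So the left side equals $P_1-3P_2+3P_3$ up to the same errors. Since $P_2^2\le P_1P_3$, this is at least $\frac34P_3$. This bounds $\rho^{-3}\|1_{2\rho}w\|^2$. Caccioppoli's inequality then bounds the gradient on $\{r<\rho\}$. ∎

**Proposition 6.** If $\omega\le1$, $r=r(y)\ge C_R$ and $x,x'\in\mathsf B$, then
$$|G(x,x')-g_{x'}(x)|\lesssim r^{-1}\log r .$$

*Proof.* If $\omega r\ge\lambda^{-2}$, evaluate the identity behind (3.3) at $x$. Since $\|G(x,\cdot)\|\lesssim\omega^{-1/2}$ by (3.3), this gives the bound $L^{-2}\omega^{-1}\le1/L$. So assume $r\le\lambda^{-2}\xi=o(L)$.

*Step 1: a graph domain.* Put the boundary point nearest to $y$ at the origin, with $y=(0,0,r)$. Fix a small $c_0$. In the ball of radius $c_0L$, the set $U$ agrees with a domain $U'=\{z_3>\eta(z')\}$, where $z'=(z_1,z_2)$. We can take $\eta$ supported in $|z'|\le2c_0L$, with
$$\eta(0)=0,\qquad\nabla\eta(0)=0,\qquad|\nabla^2\eta|\le C/L,\qquad|\partial^\beta\eta|\lesssim L^{1-|\beta|},$$
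and $C$ independent of $c_0$. By (3.1) and elliptic regularity, replacing $U$ by $U'$ changes $G(x,x')$ negligibly. We work in $U'$, where Lemma 5 also holds.

Put $s=z_3-\eta(z')$ and
$$Y=z+(z'\cdot\nabla\eta-\eta)e_3,\qquad\mathcal D=Y\cdot\nabla+\tfrac32 .$$
Then $Y\cdot\nabla s=s$, $\operatorname{div}Y=3$ and $\nabla Y=1+O(c_0)$. The unitary group $e^{\theta\mathcal D}$ preserves $H^1_0(U')$, and $e^{-\theta\mathcal D}he^{\theta\mathcal D}:H_0^1\to H^{-1}$ is smooth in $\theta$.

Its derivatives at $\theta=0$ are $M=[h,\mathcal D]$ and $M_2=[M,\mathcal D]$. These are symmetric second-order operators with uniformly bounded smooth coefficients. For small $c_0$ we have $M\ge-\nabla^2-C/L$.

*Step 2: a damped resolvent.* For $0\le\sigma\le\sigma_0$, with $\sigma_0$ small and fixed, let $G_\sigma'=(h-i\sigma M-i\omega)^{-1}$. If $(h-i\sigma M-i\omega)w=f$, the real and imaginary parts of $\langle w,f\rangle$ and elliptic regularity give
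$$(\sigma+\omega)\|w\|_{H^1}^2\lesssim|\langle w,f\rangle|,\qquad\|w\|_{H^2}\lesssim\|f\|+\|w\|.$$
The same holds for the adjoint, so $G'_\sigma$ exists.

Moreover $(-\nabla^2-1)w=f+O_{L^2}((\sigma+\omega)\|w\|_{H^2})$. If $f$ is supported in a layer $\{r\le\rho_0\}$ of fixed width, Lemma 5 therefore gives
$$\|w\|_{H^1(r<\rho_0)}^2\lesssim\|f\|\,\|w\|_{H^1(r<\rho_0)}+\|f\|^2.$$
Hence
$$\|1_{\rho_0}G'_\sigma f\|+(\sigma+\omega)^{1/2}\|G'_\sigma f\|_{H^1}\lesssim\|f\|. \tag{3.5}$$
For $\sigma=0$ this argument applies equally to $G$ on $U$.

*Step 3: sources in the layer.* Let $\chi=\chi(s)$ be smooth, with $\chi=0$ for $s\le1$ and $\chi=1$ for $s\ge2$. Put $f=[h,\chi]g_{x'}$. Let $\tilde g,\tilde f$ be the analogues of $g_{x'},f$ for the point $x$ and the potential $-A$. Then $\|f\|^2,\|\tilde f\|^2\lesssim\log\xi\lesssim1/\lambda$.

By (3.2),
$$G(\cdot,x')=\chi g_{x'}-G\big(f+O(L^{-2}|g_{x'}|)\big),$$
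and the analogous formula holds for $G(x,\cdot)=G^{\mathsf T}(\cdot,x)$. By (3.5), $\|Gf\|$ and $\|G(x,\cdot)\|$ are $O((\lambda\omega)^{-1/2})$. Write $(f_1,f_2)=\int f_1f_2$. Inserting one formula into the other gives
$$G(x,x')-g_{x'}(x)=-(\chi\tilde g,f)+(\tilde f,Gf)+O(1/L). \tag{3.6}$$

*Step 4: the differential inequality.* On the layer $1\le s\le2$ we have $|z-y|\asymp r+|z'|$ and
$$Y\cdot(z-y)=|z'|^2+(s+z'\cdot\nabla\eta)(s+\eta-r)=(1+O(c_0))|z'|^2+O(r+|z'|).$$
Put $p=|z'|^2/|z-y|$ and $d=Y\cdot\nabla|z-y|$. The last formula and its derivative along $Y$ give
$$d\ge p/2-C,\qquad|d|+|Y\cdot\nabla d|\lesssim1+p.$$
On the layer, each of $f,\tilde f,\chi\tilde g$ has the form $e^{ik|z-y|}\beta(z)$ with $|\beta|+|Y\cdot\nabla\beta|\lesssim|z-y|^{-1}$. So $f_\sigma=e^{-\sigma kd}f$ satisfies
$$|f_\sigma|+|\partial_\sigma f_\sigma-i\mathcal Df_\sigma|\lesssim e^{-c\sigma p}|z-y|^{-1},$$
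and likewise for $\tilde f_\sigma$. The squared $L^2$ norm of the right side on the layer is at most a constant times
$$\int_0^\infty e^{-c\sigma r\varrho^2/(1+\varrho)}\frac{\varrho\,d\varrho}{(1+\varrho)^2}\lesssim\log\Big(1+\frac1{\sigma r}\Big)=:l(\sigma).$$

Let $I(\sigma)=(\tilde f_\sigma,G'_\sigma f_\sigma)$. As forms on the domain of $\mathcal D$,
$$\partial_\sigma G'_\sigma=iG'_\sigma MG'_\sigma=i[\mathcal D,G'_\sigma]-\sigma G'_\sigma M_2G'_\sigma .$$
Since $\mathcal D$ is antisymmetric for $(\cdot,\cdot)$, the terms containing $\mathcal D$ cancel in $\partial_\sigma I$. By (3.5) and its transposed version, $|I|+|\partial_\sigma I|\lesssim l(\sigma)$. Therefore
$$|I(0)|\lesssim l(\sigma_0)+\int_0^{\sigma_0}l(\sigma)\,d\sigma\lesssim r^{-1}\log r .$$

For the first term of (3.6), put $W_\sigma=e^{-2\sigma kd}\chi\tilde gf$. Both $W_\sigma$ and $\partial_\sigma W_\sigma-i\operatorname{div}(YW_\sigma)$ have $L^1$ norm $\lesssim l(\sigma)$. So $\int W_0$ obeys the same bound. ∎

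Let $B_T^y$ denote $B_T$ translated to $y$.

**Corollary 7.** Uniformly in $y\in U$, for $\omega\le1$,
$$\|G\|_{L^2(U)\to H^2(\mathsf B)}+\|G^*\|_{L^2(U)\to H^2(\mathsf B)}\lesssim\omega^{-1/2}. \tag{3.7}$$
In particular $\|G1_{\mathsf B}\|$ and $\|G(\cdot,y)\|$ are $O(\omega^{-1/2})$. Moreover,
$$\|v_yF_T(h)v_y\|\lesssim\lambda^{-1},\qquad\|v_yF_T(h)v_y-B_T^y\|\lesssim\lambda^{-1}\min\{1,(\lambda r(y))^{-1}\}, \tag{3.8}$$
and for $\lambda^{-2}\le\rho\le cL$,
$$T\sum_\omega\|1_\rho G1_{\mathsf B}\|^2\lesssim\min\{1,\rho^4/r(y)\}\log\rho. \tag{3.9}$$

*Proof.* For $\omega\le1$ we have $\|1_{\mathsf B}G1_{\mathsf B}\|\lesssim1$. This follows from Proposition 6 if $r(y)\ge C_R$, and from (3.5) otherwise. Since $G^*G=GG^*=\omega^{-1}\operatorname{Im}G$, elliptic regularity gives (3.7).

To get (3.8), sum over $\omega$, using Proposition 6 for $\omega\le1$ and (3.4) for $\omega\ge1$. Here $\Phi=O(1/L)$ on $\mathsf B\times\mathsf B$, and $\log r\lesssim1/\lambda$.

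Next let $w=G1_{\mathsf B}f$ with $\omega\le1$. Then $\|w\|_{H^1(\mathsf B)}^2+\omega\|w\|^2_{H^1}\lesssim\|f\|^2$, so Lemma 5 gives $\|1_\rho w\|^2\lesssim\rho^3\|f\|^2$. Thus the terms in (3.9) are $\lesssim\min\{\rho^3,\omega^{-1},\omega^{-2}\}$, which gives the bound $\log\rho$.

If $r(y)\ge\rho^4$, the frequencies $\omega\le\lambda^{-2}/r(y)$ contribute $\lesssim\rho^3\lambda^{-2}/r(y)$. The remaining ones are negligible by (3.1). ∎

## 4. A priori bounds and compactness

Define
$$\mathsf n(\rho)=\int_{r(y)<\rho}\|\varphi_y\|^2dy,\qquad Z_m=\int_U\min\{1,\lambda^{-m}/r(y)\}\|\varphi_y\|^2dy .$$

**Lemma 8.** Fix $m\ge3$ and $n_0\ge0$, and let $\rho=\lambda^{-m}$. For small $\lambda$,
$$\mathcal G(\varphi)\ge\frac{\mathsf n(\rho)}{2\lambda}+\int_{r(y)\ge\rho}\langle\varphi_y,(\lambda^{-1}-B_T^y)\varphi_y\rangle dy+2T\sum_{n<n_0}\mathcal N(\Psi_{\omega_n})-C|\log\lambda|\,Z_{4m}.$$

*Proof.* Keep the terms $n<n_0$ in (2.4) exactly. For the others, use Lemma 4(d) with $s^2=1+\Lambda1_\rho$, noting that
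$$\|s\Psi s^{-1}\|_2^2=\int s(y)^{-2}\big(\|Gv_y\varphi_y\|^2+\Lambda\|1_\rho Gv_y\varphi_y\|^2\big)dy .$$
By (3.9), the terms containing $1_\rho G$ contribute $O(\Lambda|\log\lambda|Z_{4m})$.

For $r(y)<\rho$, the remaining coefficient of $\|\varphi_y\|^2$ is at least $\lambda^{-1}-C(\Lambda\lambda)^{-1}-C_{n_0}$. This exceeds $1/2\lambda$ if $\Lambda$ is a large constant. For $r(y)\ge\rho$, the remaining terms add up to $\lambda^{-1}-v_yF_T(h)v_y$, and we apply (3.8). ∎

Decompose orthogonally in $L^2(\mathbb R^3)$:
$$\varphi_y=u(y)\varphi_*(\cdot-y)+\varphi_y^\perp .$$
If $\omega\le1$ and $\omega r(y)\ge\lambda^{-2}$, then (3.3) and (3.7) give
$$\big\|\Psi(\cdot,y)-e^{i\Phi(\cdot,y)}(G_0*t)(\cdot-y)\,u(y)\big\|\lesssim\omega^{-1/2}\big(\|\varphi_y^\perp\|+|u(y)|/L\big). \tag{4.1}$$

**Proposition 9.** Let $K$ be a sufficiently large absolute constant, and fix $D_0$. Suppose that along a sequence $\lambda\to0$ we have $T\ge T_c(1-D_0\varepsilon^2)$, $\varphi\ne0$ and $\mathcal G(\varphi)\le0$. Then eventually $T\le2T_c$ and
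$$Z_{12}+\|\varphi^\perp\|^2\lesssim\lambda\varepsilon^2\|\varphi\|^2 .$$
Moreover, a subsequence of $L^{3/2}u(L\,\cdot)/\|u\|$ converges in $L^2(\Omega)$.

*Proof. Step 1: a recursion.* By (2.1), $\lambda^{-1}-b(T)\ge-C\varepsilon^2$. So Lemma 8 gives
$$\mathsf n(\lambda^{-m})\lesssim\lambda\varepsilon^2\|\varphi\|^2+\lambda|\log\lambda|Z_{4m}.$$
Since $Z_m\le\mathsf n(\lambda^{-m-1})+\lambda Z_{m+1}$, we obtain
$$Z_m\lesssim\lambda\varepsilon^2\|\varphi\|^2+\lambda^{1/2}Z_{4m+4}. \tag{4.2}$$
In particular $Z_{12}\lesssim\lambda^{1/2}\|\varphi\|^2$. If $T\ge2T_c$, then $\lambda^{-1}-b(T)\ge c$, and Lemma 8 with $m=3$ gives $\mathcal G(\varphi)>0$. So $T\le2T_c$.

Put $J=\varepsilon^2\|\varphi\|^2+Z_{12}/\lambda$. By (2.4), (3.8) and the spectral gap of $B_T$,
$$\lambda^{-1}\|\varphi^\perp\|^2+T\sum_\omega\mathcal N(\Psi_\omega)\lesssim J. \tag{4.3}$$

*Step 2: oscillation of $u$.* Let $1/2\lambda\le\ell\le\xi$. The interval $[1/\ell,20/\ell]$ contains $\gtrsim1/T\ell$ Matsubara frequencies. By (4.3), one of them has $\omega\mathcal N(\Psi_\omega)\lesssim J$.

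For $R_0<|x-y|<\ell$ we have $|(G_0*t)(x-y)|\gtrsim1/\ell$ by (2.2), and $|\Phi(x,y)|\lesssim\varepsilon$. Lemma 4(a) and (4.1) thus give
$$\ell^{-3}\iint_{\substack{r(x),\,r(y)\ge\ell\lambda^{-2}\\R_0<|x-y|<\ell}}|u(x)-u(y)|^2dx\,dy\lesssim J.$$
Let $\mathcal S$ be an injective map on a subset of $\{r\ge2\ell\lambda^{-2}\}$, with Jacobian $\asymp1$ and $|\mathcal Sx-x|\le\ell/4$. Compare $u(x)$ and $u(\mathcal Sx)$ with $u(z)$, and average over $\ell/2<|z-x|<3\ell/4$. This yields
$$\|u\circ\mathcal S-u\|^2\lesssim J \tag{4.4}$$
on the domain of $\mathcal S$.

*Step 3: mass near the wall.* Let $S(\rho)=\|u\|_{L^2(\rho<r<2\rho)}$, computed with the product measure in boundary normal coordinates. This measure is comparable to Lebesgue measure and invariant under normal shifts.

Take $\lambda^{-3}\le\rho\le cL$ and $\ell=\min\{\xi,\lambda^2\rho/2\}$. Shift the shell inward by $\rho$ and by $2\rho$, in steps of length at most $\ell/4$. The two images partition the next shell, so (4.4) gives
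$$S(\rho)\le2^{-1/2}S(2\rho)+C(\lambda^{-2}+\rho/\xi)J^{1/2}.$$
Iterate until $\rho\asymp L$, and use $\|u\|^2\le\varepsilon^{-2}J$. The result is
$$\int_{\rho<r<2\rho}|u|^2\lesssim(\lambda^{-4}+\rho L/\xi^2)J\qquad(\rho\ge\lambda^{-3}), \tag{4.5}$$
which is trivial for $\rho\ge cL$.

There are $O(1/\lambda)$ dyadic shells. Also $\mathsf n(\lambda^{-3})+\|\varphi^\perp\|^2\lesssim\lambda J$. Hence, for $m\le K$,
$$Z_m\lesssim(\lambda^{-5}+\lambda^{-m-1}L/\xi^2)J\lesssim\lambda^{-5}J.$$

*Step 4: conclusion.* Let $m_0=12$, $m_{i+1}=4m_i+4$ and $K=m_{14}$. Fourteen applications of (4.2) give
$$Z_{12}\lesssim\lambda\varepsilon^2\|\varphi\|^2+\lambda^7Z_K\lesssim\lambda\varepsilon^2\|\varphi\|^2+\lambda Z_{12}.$$
So $J\lesssim\varepsilon^2\|\varphi\|^2$, which proves the stated bound.

By (4.4) with $\ell=\xi$, translating the rescaled normalized function by a small vector $z$ changes it by $O(\varepsilon+|z|)$ in $L^2$ on compact subsets of $\Omega$. By (4.5), its mass within distance $\delta$ of $\partial\Omega$ is $O(\delta+\lambda^{-5}\varepsilon^2)$. The Kolmogorov–Riesz theorem gives compactness. ∎

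## 5. The lower bound

Put $a=\varepsilon T_c$ and $E=\varepsilon^2a^2L^3=\xi^2/L$. Take a sequence as in Proposition 9, and write
$$T=T_c(1-D\varepsilon^2),\qquad\tau u(x)=\nu a\,\psi_\lambda(x/L),\qquad\|\psi_\lambda\|=1,\quad\nu>0.$$
Pass to a subsequence with $\psi_\lambda\to\hat\psi$ in $L^2(\Omega)$.

Lemma 8 with $m=3$, Proposition 9 and (2.1) show first that $D\ge-o(1)$, so we may assume that $D$ converges. They then give, for every fixed $n_0$,
$$\frac{\mathcal G(\varphi)}E\ge-\nu^2\Big(\frac D{2\pi^2}+o(1)\Big)+\frac{2T}E\sum_{n<n_0}\mathcal N(\Psi_{\omega_n}). \tag{5.1}$$

**Proposition 10.** The amplitude $\nu$ is bounded and $\hat\psi\in H^1(\Omega)$. If $\nu\to\nu_0$, then
$$\liminf\frac{2\pi^2\mathcal G(\varphi)}{\nu^2E}\ge\kappa_1\|\Pi\hat\psi\|^2-\lim D+\kappa_2\nu_0^2\int_\Omega|\hat\psi|^4 . \tag{5.2}$$

*Proof.* Fix $n$, so that $\omega=\omega_n\asymp T_c$. Take $f\in C_c^\infty(\Omega;\mathbb R)$ and $\mathbf w\in C_c^\infty(\Omega;\mathbb C^3)$. We apply Lemma 4(c) to the compressions to $L^2(U)$ of
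$$\Theta_1=a^2G_0f(\cdot/L)G_0^*,\qquad\Theta_2(x,y)=-\frac{i\nu a}L\,G_0(x-y)\,(x-y)\cdot\mathbf w(y/L).$$
Their operator norms are $O(\varepsilon^2)$ and $O(\nu\varepsilon^2)$, because the Fourier transform of $xG_0(x)$ is $O(\omega^{-2})$.

*The quartic term.* By Proposition 9, $\mathsf n(\lambda^{-2}\xi)=o(\|u\|^2)$. So (4.1), (3.7) and (2.2) give
$$\|\Psi-\tau G_0u\|_2=o(\omega^{-1/2}\|u\|). \tag{5.3}$$
The kernel of $G_0^*G_0$ decays on the scale $\xi\ll L$. Hence (2.3) gives
$$2\operatorname{Tr}\Theta_1\Psi\Psi^*-\|\Theta_1\|_2^2\ge\frac{ET_c^2}{8\pi\omega^3}\Big(2\nu^2\int f|\hat\psi|^2-\int f^2-o(1+\nu^2)\Big). \tag{5.4}$$
Suppose $\nu\to\infty$ along a subsequence. Take $\mathbf w=0$, $n_0=1$, and a fixed $f$ with $\int f|\hat\psi|^2$ large. Then (5.1) gives $\mathcal G>0$, a contradiction. So $\nu$ is bounded.

*The gradient term.* Up to a negligible error, $\Theta_2$ is supported where $r(x),r(y)\gtrsim L$. There we use (4.1) for both $\Psi$ and $\Psi^{\mathsf T}$. By Proposition 9, the error is $o(\varepsilon\omega^{-1/2}\|u\|)$ in Hilbert–Schmidt norm.

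The term $q$ of (2.2) meets only the part of $\Theta_2$ with $|x-y|\le R_0$. That part has norm $O(\omega^{3/2}\|\Theta_2\|_2)$, and $\omega^2\ll\varepsilon$. Therefore, up to $o(\nu^2E/T_c)$,
$$\langle\Theta_2,\Psi-\Psi^{\mathsf T}\rangle=\frac{i\nu a\tau_\omega}L\iint|G_0(z)|^2\,z\cdot\overline{\mathbf w(y/L)}\,\big[e^{i\Phi}u(y)-e^{-i\Phi}u(y+z)\big]dy\,dz,$$
where $\Phi=\Phi(y+z,y)=-z\cdot A(y/L)/L+O(|z|^2/L^2)$.

Substitute $y\to y-z$ in the second term, and expand the smooth factors to first order in $z/L$. By (2.3),
$$2\operatorname{Re}\langle\Theta_2,\Psi-\Psi^{\mathsf T}\rangle-\|\Theta_2\|_2^2\ge\frac{\nu^2ET_c^2}{6\pi\omega^3}\Big(2\operatorname{Re}\langle\Pi\cdot\mathbf w,\hat\psi\rangle-\|\mathbf w\|^2-o(1)\Big). \tag{5.5}$$

Insert (5.4) and (5.5) into (5.1), taking $f=0$ if $\nu_0=0$. Let $\lambda\to0$ and then $n_0\to\infty$, using
$$2T^3\sum_\omega\omega^{-3}=\frac{7\zeta(3)}{4\pi^3}. \tag{5.6}$$
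Finally, take the supremum over $f$ and $\mathbf w$. It is finite because $\mathcal G\le0$. Hence the distribution $\Pi\hat\psi$ lies in $L^2(\Omega)$, and (5.2) follows. ∎

## 6. The upper bound and the proof of Theorem 1

**Proposition 11.** Let $\psi\in C^\infty(\bar\Omega)$ and $T=T_c(1-D\varepsilon^2)$, with $D$ bounded. Put $\tau u(x)=a\psi(x/L)$ and
$$\varphi(x,y)=\tfrac12\varphi_*(x-y)(u(x)+u(y))\qquad\text{on }U\times U.$$
Then $2\pi^2\mathcal G(\varphi)\le E\,(\mathcal E_D(\psi)+o(1))$.

*Proof.* Since $E=a^2L\xi^2$, errors of size $\lambda^{-3}a^2L^2$ are $o(E)$. For $r(y)>R_0$ we have $\varphi_y=u(y)\varphi_*(\cdot-y)+O(a/L)$. By (3.8) and (2.1), the quadratic term in (2.4) is therefore
$$-DE\|\psi\|^2/2\pi^2+o(E).$$
By Schur's test, $\|\Psi\|\lesssim a/\omega\lesssim\varepsilon$. So Lemma 4(b) applies at every frequency.

*The quartic term.* For all $\omega$,
$$\|\Psi\Psi^*\|_2^2\le\|\Psi\|^2\|\Psi\|_2^2\lesssim a^4L^3\omega^{-3}=ET_c^2\omega^{-3}.$$
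For fixed $n$, (5.3) holds again, and (2.3) gives
$$\|\Psi\Psi^*\|_2^2=\frac{ET_c^2}{8\pi\omega^3}\Big(\int_\Omega|\psi|^4+o(1)\Big).$$

*The gradient term for $\omega\ge1$.* By (3.4), $\Psi(x,y)=(G_0*t)(x-y)u(y)$ up to an error of norm $O(aL/\omega)$. By Plancherel's theorem, $\||x|\,G_0*t\|\lesssim1/\omega$. So $\|\Psi-\Psi^{\mathsf T}\|_2\lesssim aL/\omega$, and these frequencies contribute $O(a^2L^2)$.

*The gradient term for $\omega\le1$.* By (2.2), $t=\tau_\omega\delta_0+(h_0-i\omega)q$. For $r(y)>R_0$ this gives
$$G\,t(\cdot-y)=\tau_\omega G(\cdot,y)+q(\cdot-y)-G(h-h_0)q(\cdot-y).$$
The last term is $O(L^{-1}\omega^{-1/2})$ by the dual form of (3.7). For $r(y)\le R_0$ we use (3.7) directly. Since $q$ is even, it follows that
$$\|\Psi-\Psi^{\mathsf T}-\tau_\omega(Gu-uG^{\mathsf T})\|_2^2\lesssim a^2L^2/\omega .$$
These errors, multiplied by $T$, sum to $O(a^2L^2/\lambda)=o(E)$.

Now $Gu-uG^{\mathsf T}=G(u\bar h-hu)G^{\mathsf T}$. The middle factor is a first-order operator with coefficients $O(a/L)$, so $\|G(u\bar h-hu)\|\lesssim a/L\omega$. By (3.7), every column of the kernel of $Gu-uG^{\mathsf T}$ has norm $\lesssim aL^{-1}\omega^{-3/2}$. By antisymmetry, so does every row. In particular,
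$$\|Gu-uG^{\mathsf T}\|_2^2\lesssim ET_c^2\omega^{-3}.$$

For fixed $n$, we may discard the rows and columns with $r<\lambda^{-2}\xi$, since this set has volume $o(L^3)$. On the rest, (3.3) lets us replace the kernel by
$$G_0(x-y)\big[e^{i\Phi(x,y)}u(y)-e^{-i\Phi(x,y)}u(x)\big].$$
Taylor expansion and (2.3) give
$$|\tau_\omega|^2\|Gu-uG^{\mathsf T}\|_2^2=\frac{ET_c^2}{6\pi\omega^3}\big(\|\Pi\psi\|^2+o(1)\big).$$
Sum over $n$ by dominated convergence, and use (5.6). ∎

**Proof of Theorem 1.** It suffices to argue along subsequences, allowing $D$ to depend on $\lambda$.

(i) By Lemma 3 we must compute $\inf\mathcal G$. The upper bound follows from Proposition 11 and the density of $C^\infty(\bar\Omega)$ in $H^1(\Omega)$. For the lower bound we need only consider $\varphi\ne0$ with $\mathcal G(\varphi)\le0$. For these, (5.2) gives $\liminf2\pi^2\mathcal G/E\ge\mathcal E_D(\nu_0\hat\psi)$.

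(ii) Apply this to $\varphi=-2\lambda v\alpha$. By Lemma 3 and (i), $\psi=\nu_0\hat\psi$ is a minimizer; if $\varphi=0$, take $\psi=0$. The stated expansion follows from $\|\varphi^\perp\|=o(\|u\|)$ and $t/\tau\to Vj/e_0$.

(iii) Suppose that along a sequence we have $T\ge T_c(1-D_1\varepsilon^2)$, $\Gamma\ne\Gamma_0$ and $\mathcal F(\Gamma)\le\mathcal F(\Gamma_0)$. Then $v\alpha\ne0$, because $\Gamma_0$ is the unique minimizer at zero coupling. Now (5.2) gives $0\ge D_c-D_1$, a contradiction. The second statement follows from (i), since $\min\mathcal E_D<0$ for $D>D_c$. ∎

## 7. Larger samples: proof of Theorem 2

For $R>0$, put $w_R(s)=(s/R)\operatorname{artanh}(R/s)$ and
$$\mathfrak m(R)=\int_R^\infty w_R(s)\big(j(s)^2-2j(s)j(R)\big)ds+\frac{\pi-R}2\,j(R)^2,$$
where the integral is improper.

**Lemma 12.** $\mathfrak m(R)>0$ for all $R>0$.

*Proof. The case $R\le\pi$.* We have $w_R\ge1$, $\int_R^\infty(w_R-1)=R/2$, and $\int_0^\infty j=\int_0^\infty j^2=\pi/2$. Hence
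$$\mathfrak m(R)=\int_R^\infty(w_R-1)(j-j(R))^2+\frac\pi2(1-j(R))^2-\int_0^R(j-j(R))^2 .$$
On $[0,R]$ we have $0\le j-j(R)\le(1-j(R))j$. So the last integral is smaller than the middle term.

*The case $R\ge\pi$.* Put $x=2R$, $S=\sin R$, $C=\cos R$ and
$$f(x)=\int_0^\infty\frac{e^{-xy}}{1+y^2}dy,\qquad p(x)=\int_0^xf=\log x+\gamma_E+\int_0^\infty\frac{ye^{-xy}}{1+y^2}dy,$$
where $\gamma_E$ is Euler's constant. The last integral lies in $(0,x^{-2})$, and Jensen's inequality gives $f\ge x/(x^2+2)$. So for $x\ge2\pi$,
$$0.57\le p-\log x\le0.61,\qquad0.95\le xf\le1 .$$
From $\operatorname{artanh}\frac1{1+z}=\int_0^\infty e^{-zy}\frac{1-e^{-2y}}{2y}dy$ we get
$$2\int_R^\infty\operatorname{artanh}(R/s)\sin s\,ds=Cp+S(\pi/2-f).$$

Next, $y^{-1}\operatorname{artanh}(1/y)=\sum_{m\text{ odd}}m^{-1}y^{-m-1}$ has integral $\pi^2/8$ over $(1,\infty)$. Define real numbers $c_1,s_1$ by
$$c_1+is_1=\sum_{m\text{ odd}}\frac1m\int_0^\infty\frac{e^{ixz}\,dz}{(1+z)^{m+1}}=\sum_{m\text{ odd}}\frac1m\int_0^\infty\frac{y^me^{-y}}{m!}\frac{dy}{y-ix}.$$
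Substituting into the definition of $\mathfrak m$ gives
$$R\,\mathfrak m(R)=\Big(P-\frac{c_1}2\Big)C^2+\Big(Q+\frac{c_1}2\Big)S^2-\Big(\frac{2p}x-s_1\Big)SC, \tag{7.1}$$
where $P=\pi^2/16$ and $Q=\pi^2/16-\frac12+2f/x$.

The $m$-th integral has positive real part and modulus at most $\min\{1/x,1/m\}$. By Jensen's inequality, its imaginary part is at least $x/(x^2+(m+1)(m+2))$. Thus
$$c_1\ge0,\qquad x|c_1+is_1|\le2+\tfrac12\log x,\qquad xs_1\ge\frac{x^2}{x^2+6}+\frac{x^2}{3(x^2+20)}\ge1 .$$
In particular $0\le c_1/2\le0.24<P-Q$, so
$$4x^2(P-c_1/2)(Q+c_1/2)\ge4x^2PQ\ge0.288x^2+4.6 .$$
Also $0\le2p-xs_1\le2\log x+0.22$.

At $x=2\pi$ we have $(2\log x+0.22)^2<15.2$ and $0.288x^2+4.6>15.9$. For $x\ge2\pi$, the derivative of the first expression is below $2.5$ and that of the second is above $3.6$. So the quadratic form (7.1) is positive definite. ∎

**Proof of Theorem 2.** Write $\mathcal G(s\varphi)=s^2\mathcal Q(\varphi)+O(s^4)$, where
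$$\mathcal Q(\varphi)=\lambda^{-1}\|\varphi\|^2-\langle\Delta,\mathcal L\Delta\rangle,\qquad\mathcal L\Delta=2T\sum_\omega(G\Delta G^*+G^*\Delta G).$$
By Lemma 3, it suffices to find $\varphi$ with $\mathcal Q(\varphi)<0$. In the spectral representation of $h$, $\mathcal L$ multiplies by $(\tanh\frac e{2T}+\tanh\frac{e'}{2T})/(e+e')$. So $\mathcal L\ge0$.

*The trial state.* We adapt the one in [8]. Let $\Omega$ agree with $\{x_3>0\}$ in a ball around $0$. Take a real $\psi\in C_c^\infty$ supported in the concentric ball of half the radius, with $\psi(0)\ne0$, and put $u=\psi(\cdot/L)$. By (3.1), replacing $U$ by the half-space changes $\mathcal Q$ by $o(1)$ for the state below.

Let $y^*$ be the mirror image of $y$. For radial $f$, write $f^-(x,y)=f(x-y)-f(x-y^*)$. Then $G=G_0^-$ on the half-space.

Put $b=b(T)$, $F=F_T(h)$ and $\alpha_*=b^{-1}F_T(h_0)t$. Then $V\alpha_*=t$ and $\int V\alpha_*^2=1$. The formula
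$$\alpha_*=\frac{4T}b\sum_\omega\omega^{-1}\operatorname{Im}(G_0*t) \tag{7.2}$$
and (2.2) give $|\alpha_*(x)|\lesssim e^{-cT|x|}/(1+|x|)$. They also give the pointwise limits $\alpha_*\to j/\sqrt{e_0}$ and $t*\alpha_*\to j$. We choose
$$\varphi(x,y)=\tfrac12v(x-y)\,\alpha_*^-(x,y)\,(u(x)+u(y)).$$

*Reduction to a boundary term.* Let $\mathsf t$ be the operator with kernel $t^-$. It is uniformly bounded and commutes with $G$, and $F\mathsf t$ has kernel $b\alpha_*^-$. Write $\Delta=\Delta_0+\Delta_1$ with $\Delta_0=\mathsf tu$. Then $\Delta_1$ is supported in $|x-y|\le R_0$, and $\|\Delta_1\|_2\lesssim L$. The explicit kernels give
$$\|G\Delta_1\|_2\lesssim L\min\{\omega^{-1/2},\omega^{-1}\},\qquad\|[u,G]\|_2\lesssim L^{1/2}\max\{\omega^{-3/2},\omega^{-3/4}\},$$
as well as $\|[u,F]\|_2\lesssim L^{1/2}\xi^{3/2}$ and $\|[u,\mathsf t^2]\|_2\lesssim L^{1/2}$.

Commuting $u$ to the right in $\mathcal L\Delta_0$ gives
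$$\langle\Delta_1,\mathcal L\Delta_0\rangle=\langle\Delta_1,F\Delta_0\rangle+O(L^{3/2}\xi).$$
Moreover,
$$\langle\Delta_0,\mathcal L\Delta_0\rangle-\langle\Delta_0,F\Delta_0\rangle=\tfrac14\operatorname{Tr}[u,\mathsf t^2][u,F]-2T\sum_\omega\|\mathsf t[u,G]\|_2^2=O(L\xi^2).$$
Both errors are $o(L^2/\lambda)$, because $L\gg\lambda\xi^2$.

Now use $\langle\Delta_1,\mathcal L\Delta_1\rangle\ge0$, $\langle\Delta,F\Delta_0\rangle=b\|\varphi\|^2$ and $\lambda^{-1}=b+O(\varepsilon^2)$. We obtain
$$\mathcal Q(\varphi)\le\langle\Delta_0,F\Delta_0\rangle-b\|\varphi\|^2+o(L^2/\lambda)=b\int_{y_3>0}u(y)^2\beta(y_3)\,dy+o(L^2/\lambda),$$
where
$$\beta(y_3)=1-(t*\alpha_*)(y-y^*)-\int_{x_3>0}V(x-y)\,\alpha_*^-(x,y)^2dx .$$
In the last step we replaced $\frac14(u(x)+u(y))^2$ by $u(y)^2$, which by symmetry costs $O(L/\lambda)$. Since $|\beta(s)|\lesssim e^{-cTs}/(1+s)$, we may also replace $u(y)$ by $u(y',0)$, at a cost $O(\varepsilon L^2/\lambda)$.

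*The sign.* We may pass to the limit $\lambda\to0$ in $\int_0^\infty\beta$. For the term quadratic in $\alpha_*(x-y^*)$, this is dominated convergence. For the linear terms, integrating by parts in each summand of (7.2) shows that the tail $y_3>s$ is $O(1/s)$, uniformly in $\lambda$.

To compute the limit, fix $z=x-y$ with $|z|=R$, and change variables from $y_3$ to $s=|x-y^*|$. Averaging over the direction of $z$ turns $dy_3$ into $\frac12w_R(s)\,ds$. The excluded interval $0<y_3<-z_3$ has mean length $R/4$. Also $\int_0^\infty j(2y_3)\,dy_3=\pi/4$. Therefore
$$\int_0^\infty\beta\ \longrightarrow\ -\frac1{2e_0}\int V(z)\,\mathfrak m(|z|)\,dz,$$
which is negative by Lemma 12. So $\mathcal Q(\varphi)\le-cL^2/\lambda$ for small $\lambda$. ∎

**Corollary 13.** For every $V$ as in Section 1 and all small $\lambda$, the critical temperature of the linearized BCS equation on the Dirichlet half-space in $\mathbb R^3$ is strictly larger than $T_c$.

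*Proof.* By [8, Theorem 1.3], it suffices that $\int V\tilde m>0$, where up to a positive factor
$$\tilde m(x)=\int_{\mathbb R}\Big(j(z,x_2,x_3)^2-\big(j(z,x_2,x_3)-j(x)\big)^21_{|z|<|x_1|}\Big)dz-\pi j(x)^2 .$$
The integral $\int_{\mathbb R}j(z,x_2,x_3)\,dz=\pi J_0\big(\sqrt{x_2^2+x_3^2}\big)$ has mean $\pi j(R)$ over the sphere $|x|=R$. With the change of variables above, the mean of $\tilde m$ over that sphere is $2\mathfrak m(R)$. Lemma 12 applies. ∎

No smallness of the chemical potential is needed, as was expected in [8, Remark 1.5].

## References

1. P. G. de Gennes, Boundary effects in superconductors, *Rev. Mod. Phys.* 36 (1964), 225–237.
2. A. Samoilenka, E. Babaev, *Phys. Rev. B* 101 (2020), 134512; *Phys. Rev. B* 103 (2021), 224516.
3. R. L. Frank, C. Hainzl, R. Seiringer, J. P. Solovej, Microscopic derivation of Ginzburg–Landau theory, *J. Amer. Math. Soc.* 25 (2012), 667–713; The external field dependence of the BCS critical temperature, *Comm. Math. Phys.* 342 (2016), 189–216.
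4. A. Deuchert, C. Hainzl, M. O. Maier, Microscopic derivation of Ginzburg–Landau theory and the BCS critical temperature shift in general external fields, *Calc. Var. PDE* 62 (2023), 203; see also arXiv:2105.05623.
5. R. L. Frank, C. Hainzl, D. H. Ou Yang, From Bogoliubov–de Gennes to Ginzburg–Landau: critical points near $T_c$ in the non-magnetic case, arXiv:2605.26008.
6. R. L. Frank, M. Lemm, B. Simon, Condensation of fermion pairs in a domain, *Calc. Var. PDE* 56 (2017), 54.
7. C. Hainzl, B. Roos, R. Seiringer, Boundary superconductivity in the BCS model, *J. Spectr. Theory* 12 (2022), 1507–1540.
8. B. Roos, R. Seiringer, BCS critical temperature on half-spaces, arXiv:2306.05824.
9. B. Roos, Linear criterion for an upper bound on the Bardeen–Cooper–Schrieffer critical temperature, arXiv:2407.00796.
10. M. Lemm, B. Roos, A first-order phase transition in spin-imbalanced BCS theory of superconductivity, arXiv:2610.38961.
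11. S. Fournais, B. Helffer, *Spectral Methods in Surface Superconductivity*, Birkhäuser, 2010.
12. E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, *Comm. Math. Phys.* 78 (1981), 391–408.
13. V. Ivrii, Short loops and pointwise spectral asymptotics, arXiv:1005.0713.
14. R. L. Frank, C. Hainzl, E. Langmann, The BCS critical temperature in a weak homogeneous magnetic field, *J. Spectr. Theory* 9 (2019), 1005–1062.
15. J. Bourgain, H. Brezis, P. Mironescu, Another look at Sobolev spaces, in *Optimal Control and Partial Differential Equations*, IOS Press, 2001, 439–455.
16. R. L. Frank, C. Hainzl, S. Naboko, R. Seiringer, The critical temperature for the BCS equation at weak coupling, *J. Geom. Anal.* 17 (2007), 559–568.
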